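\documentclass[oneside]{amsart}
\usepackage{amssymb}
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\st}{\mathfrak{s}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Permutations, Perimetry, Polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The interchange process has infinite cycles at all large times on every graph
whose balls have volume of order $r^{d}$, $d>2$, and satisfy the matching
isoperimetric inequality. This covers $\Z^{3}$ and $\Z^{4}$, and proves
T\'oth's conjecture that infinite cycles appear in every dimension $d\geq3$.
\end{abstract}
\maketitle

Which geometric properties of a graph force a phase transition? For percolation,
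Benjamini and Schramm \cite{BS96} proposed isoperimetry as the answer. Kozma
\cite{K07} confirmed this for planar graphs of polynomial growth, and Teixeira
\cite{Te16} traded planarity for an isoperimetric inequality inside balls. After
\cite{DGRSY20,EST25} the question has been settled for all graphs of
isoperimetric dimension greater than $1$; see \cite{HST26} and the references
there. Here we take it up for the \emph{interchange process}. Put a particle on
every vertex and a Poisson clock of rate $1$ on every edge. When a clock rings,
the two particles at the ends of its edge change places. Let $\pi_{\beta}(x)$ be
the position at time $\beta$ of the particle which started at $x$. Every cycle of
the permutation $\pi_{\beta}$ lies in a cluster of percolation with
$p=1-e^{-\beta}$. So an infinite cycle implies $p_{c}<1$, but it is a much more
fragile object: a single extra ring can cut a cycle in two.

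T\'oth \cite{T93} conjectured that on $\Z^{d}$, $d\geq3$, infinite cycles exist
when $\beta$ is large. Long cycles were found on trees by Angel \cite{A03} and
Hammond \cite{H13}, and on the complete graph by Schramm \cite{S05}. Elboim and
Sly \cite{ES22} proved the conjecture for $d\geq5$. To our knowledge dimensions
$3$ and $4$ have remained open. We prove the conjecture in all dimensions
$d\geq3$, using only volume growth and isoperimetry.

\begin{thm*}
Let $G=(V,E)$ be a connected graph. Suppose that there are $d>2$ and $K\geq1$
such that every closed ball $B=B(x,r)$, $r\geq1$, satisfies
\begin{enumerate}
\item[(V)] $K^{-1}r^{d}\leq|B|\leq Kr^{d}$; and
\item[(I)] for every $S\subset V$, the number of edges inside $B(x,Kr)$ with
exactly one end in $S$ is at least
$(Kr)^{-1}\min(|B\cap S|,|B\setminus S|)$.
\end{enumerate}
Then there is a $\beta_{0}<\infty$ such that for every $\beta\geq\beta_{0}$ the
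permutation $\pi_{\beta}$ has an infinite cycle almost surely. If $G$ is also
transitive, the probability that a given vertex lies on an infinite cycle is
bounded below uniformly in $\beta\geq\beta_{0}$.
\end{thm*}

Conditions (V) and (I) are a scale-invariant form of the two hypotheses of
\cite{K07}, with dimension $2$ in place of $1$ and without planarity. They are
preserved by rough isometries of bounded degree graphs \cite{CS95}. They hold for
$\Z^{d}$, $d\geq3$, and for all transient Cayley graphs of polynomial growth. We
do not know whether isoperimetric dimension greater than $2$ is enough by itself,
and we prove nothing about the expected absence of infinite cycles on $\Z^{2}$.

The main new tool is Lemma \ref{lem:det}. It says that deleting all finite cycles
does little damage to any part of the graph which is still well connected to
infinity. Its only input is a lower bound on a Dirichlet form. The determinant
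behind it is the one in the BEST theorem on Euler tours \cite{AB51}, and a related
determinant was used for the interchange process by Alon and Kozma \cite{AK13}.
Compensating an exponential moment by a determinant follows Disertori, Spencer
and Zirnbauer \cite{DSZ10}. The union bound over binary trees is familiar from
random interlacements \cite{R15}, and pruning of expanders is standard. The
Heisenberg ferromagnet, where permutations are weighted by $2^{\#\text{cycles}}$,
was recently shown to order \cite{O26}. As we recall it, that proof also pins
cycles and compares them with a random walk. It concerns a different measure and
is not used here.

Constants $c,C$ depend only on $K$ and $d$ and may change from line to line.
Further dependence is shown by a subscript, as in $c_{k}$. No constant depends on
$\beta$.

\begin{proof}
We first prove an estimate for finite directed graphs. We then describe two
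auxiliary constructions, which are carried out in the appendices, and finally
combine the three.

\medskip\noindent\emph{Deleting cycles.}
Let $D$ be a finite directed multigraph, loops allowed, in which every vertex $v$
has in-degree and out-degree both equal to $q_{v}$. One vertex $\dagger$ is
distinguished. An edge $e$ goes from its tail $e^{-}$ to its head $e^{+}$. For a
set of edges $E'$ put
\[
\cE_{E'}(f)=\sum_{e\in E'}\bigl(f(e^{+})-f(e^{-})\bigr)^{2}.
\]
A \emph{pairing} is a permutation $\tau$ of the edges with $\tau(e)^{-}=e^{+}$
for all $e$. Fix an order on the edges. Given $\tau$, delete all its cycles which
avoid $\dagger$, one edge at a time. The cycles are taken in the order of their
last edges, and each is traversed starting from its last edge.

Suppose that a rule assigns to every sequence of distinct edges, thought of as
the edges deleted so far, a set $U\not\ni\dagger$ of \emph{active} vertices. We
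require that $U$ can only shrink when the sequence is extended. We also require,
for every sequence, that
\begin{equation}\label{eq:trace}
\sum_{v\in U}q_{v}f(v)^{2}\leq\kappa\,\cE_{E'}(f)
\qquad\text{whenever }f(\dagger)=0,
\end{equation}
where $E'$ is the set of undeleted edges, or this set with any one edge removed.

\begin{lem}\label{lem:det}
Let $\tau$ be a uniform pairing. Let $N$ be the number of edges whose tail is
active just before they are deleted, and let $U_{0}$ be the initial active set.
Then
\[
\EE\lambda^{N}\leq2^{|U_{0}|},\qquad\text{where }\lambda=1+\frac{1}{4\kappa}.
\]
\end{lem}

To prove the lemma we reveal $\tau$ gradually. A \emph{state} consists of a
multigraph $D'$ with equal in- and out-degrees $q'_{v}\le q_v$, a set $A$ of its
edges called \emph{pins}, and possibly one distinguished pin $a$. All edges at
$\dagger$ are always pins. A pairing of $D'$ is \emph{consistent} with the state
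if each of its cycles contains a pin and, when $a$ is present, the cycle
$\gamma_{a}$ through $a$ contains no other pin. We start from $D$ with every edge
pinned, and move as follows.
\begin{itemize}
\item In the state $(D',A)$, let $a$ be the first pin which does not touch
$\dagger$. If there is none, the state is final. If $\gamma_{a}$ contains another
pin, pass to $(D',A\setminus\{a\})$. Otherwise declare $a$ deleted and pass to
$(D',A,a)$. The edge $a$ stays in $D'$ for now, as a stand-in for the part of its
cycle deleted so far.
\item In the state $(D',A,a)$, look at $e=\tau(a)$. If $e=a$, pass to
$(D'-a,A\setminus\{a\})$. Otherwise $e\notin A$ and $e^{-}=a^{+}$. Declare $e$
deleted, remove it from $D'$, and move the head of $a$ to $e^{+}$.
\end{itemize}
This defines a finite tree of states, in which we keep even the children that
have no consistent pairing. The consistent pairings of a state correspond
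bijectively to those of its children. Every pairing of $D$ gives a path down the
tree, along which edges are deleted in the order prescribed above.

Give the vertices weights $z_{v}>0$, and write $z(\gamma)=\prod_{e\in\gamma}
z_{e^{-}}$. Summing over all pairings $\tau$ of $D'$, and multiplying over the
cycles $\gamma$ of $\tau$, define
\begin{align*}
F(D',A)&=\sum_{\tau}\ \prod_{\gamma\cap A=\emptyset}\bigl(1-z(\gamma)\bigr),\\
F(D',A,a)&=\sum_{\tau:\,\gamma_{a}\cap A=\{a\}}z(\gamma_{a}\setminus\{a\})
\prod_{\gamma\cap A=\emptyset}\bigl(1-z(\gamma)\bigr).
\end{align*}
When $z\equiv1$, $F$ counts the consistent pairings. For all $z$ and every state
$\st$ which is not final,
\begin{equation}\label{eq:rec}
F(\st)=\sum_{\st'\text{ child of }\st}w(\st')F(\st'),
\end{equation}
where $w(\st')=z_{e^{-}}$ if the move to $\st'$ deletes an edge $e$, and
$w(\st')=1$ otherwise. For the first kind of move this is the identity
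$1=(1-z(\gamma_{a}))+z(\gamma_{a})$, applied to the pairings with
$\gamma_{a}\cap A=\{a\}$. For the second it is summation over $\tau(a)$.

Next we evaluate $F$. Let $n(v,v')$ be the number of edges of $D'$ from $v$ to
$v'$ which are not pins, and put
\[
L=\operatorname{diag}(q'_{v}/z_{v})-n,\qquad
\omega=q'_{\dagger}!\prod_{v}(q'_{v}-1)!\,.
\]
Here and in the next formula $v$ runs over the vertices other than $\dagger$ with
$q'_{v}\geq1$. We claim that
\begin{equation}\label{eq:det}
F(D',A)=\omega\det L\prod_{v}z_{v},\qquad
F(D',A,a)=\omega\det L\cdot L^{-1}(a^{+},a^{-})\prod_{v\neq a^{-}}z_{v},
\end{equation}
where $\det L\cdot L^{-1}$ means the adjugate if $L$ is singular.

Let $\Pi$ be the permutation matrix of $\tau$. Let $Z$ be the diagonal matrix with
entry $z_{e^{-}}$ at $e\notin A$ and $0$ at the pins. The product in $F(D',A)$ is
$\det(I-Z\Pi)$. For uniform $\tau$, the mean of any minor of $\Pi$ equals the
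same minor of the mean $P$ of $\Pi$. Indeed, if two of its rows belong to edges
with the same head, then exchanging the successors of these edges changes the
sign of the minor, and the two rows of $P$ are equal, so both sides vanish. If
all the heads are different, the rows are independent. Hence
\[
F(D',A)=\det(I-ZP)\,q'_{\dagger}!\prod_{v}q'_{v}!\,,\qquad
P(e,e')=\mathbf{1}\{e^{+}=e'^{-}\}/q'_{e^{+}}.
\]
Since $P$ factors through the vertices, $\det(I-ZP)=\det(I-Q)$ with
$Q=\operatorname{diag}(z_{v}/q'_{v})\,n$. This is the first formula. Now unpin
$a$ and give it a weight $t$ of its own. This subtracts $tF(D',A,a)$ from
$F(D',A)$, and it adds $t/q'_{a^{-}}$ to the entry $Q(a^{-},a^{+})$. Comparing
the coefficients of $t$ gives the second formula.

Write $F_{U}$ and $L_{U}$ when $z=\lambda$ on $U$ and $z=1$ elsewhere. Let $U$ be
the active set of a state $\st$ or of its parent. We claim that
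\begin{equation}\label{eq:switch}
0\leq F_{U'}(\st)\leq2^{|U\setminus U'|}F_{U}(\st)
\qquad\text{for all }U'\subset U.
\end{equation}
Put $\mu_{v}=q'_{v}(1-1/\lambda)\leq q_{v}/(4\kappa)$, so that
$L_{U}=L_{\emptyset}-\operatorname{diag}(\mu\mathbf{1}_{U})$. Extend $f$ by zero
to the remaining vertices. As in- and out-degrees agree,
\[
\langle f,L_{\emptyset}f\rangle
=\frac12\sum_{e\notin A}\bigl(f(e^{+})-f(e^{-})\bigr)^{2}
+\frac12\sum_{e\in A}\bigl(f(e^{+})^{2}+f(e^{-})^{2}\bigr).
\]
The graph $D'$ contains all undeleted edges. So by \eqref{eq:trace}, applied to
$|f|$, the right side is at least $2\sum_{U}\mu_{v}f(v)^{2}$. Therefore
$\langle f,L_{U}f\rangle\geq\sum_{U}\mu_{v}f(v)^{2}$, and the same holds for
every subset of $U$.

Replace $L$ by $L+\varepsilon I$ in \eqref{eq:det}; we let
$\varepsilon\downarrow0$ at the end. Then $L_{U}$ has positive definite symmetric
part and nonpositive entries off the diagonal. So $\det L_{U}>0$, and
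$L_{U}^{-1}=\int_{0}^{\infty}e^{-tL_{U}}dt$ has nonnegative entries, which
decrease when the diagonal of $L_U$ increases. For $v\in U$ and
$g=L_{U}^{-1}\mathbf{1}_{v}$ we have
$g(v)=\langle g,L_{U}g\rangle\geq\mu_{v}g(v)^{2}$. Hence removing $v$ from $U$
multiplies $\det L_{U}$ by $1+\mu_{v}g(v)\leq2$. It does not increase any other
factor in \eqref{eq:det}. Removing the vertices of $U\setminus U'$ one by one
proves \eqref{eq:switch}.

Finally, let $\Sigma(\st)$ be the sum, over the pairings consistent with $\st$,
of $\lambda$ raised to the number of future deletions at active tails. We show
that $\Sigma(\st)\leq2^{|U|}F_{U}(\st)$, where $U$ is the active set of $\st$. At
a final state $\Sigma=F_{\emptyset}$, and this is \eqref{eq:switch}. Otherwise
let $U'$ denote the active set of a child $\st'$. By induction,
\eqref{eq:switch} and \eqref{eq:rec},
\begin{multline*}
\Sigma(\st)=\sum_{\st'}w(\st')\Sigma(\st')
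\leq\sum_{\st'}w(\st')\,2^{|U'|}F_{U'}(\st')\\
\leq2^{|U|}\sum_{\st'}w(\st')F_{U}(\st')=2^{|U|}F_{U}(\st).
\end{multline*}
At the root $F$ is the number of pairings of $D$, whatever the weights. This
proves Lemma \ref{lem:det}.

\medskip\noindent\emph{Two constructions.}
An \emph{$s$-net} is a maximal set of vertices of $G$ at mutual distances greater
than $s$. Two points of an $s$-net are \emph{adjacent}, written $u\sim u'$, if
their distance is at most $4s$. Put $R=\sqrt{\beta}$, fix an $R$-net $X$, and
call its points \emph{cells}.

The first construction is deterministic, and is the only place where we need
$d>2$. To every set $H\subset X$ of holes it assigns a set
$W(H)\subset X\setminus H$, which decreases as $H$ grows. It also provides a
family of finite subsets of $X$ called \emph{witnesses}, not depending on $H$,
with the following properties.
\begin{enumerate}
\item[(H1)] To each cell $u$ belongs a family of witnesses such that $u\in W(H)$
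whenever $H$ contains none of them. Their sizes are powers of $2$, and at most
$C^{n}$ of them have size $n$.
\item[(H2)] A ball of radius $\rho R$, $\rho\geq1$, contains at most $C\rho$
points of any witness.
\item[(H3)] For every witness $Y$, every $H$ and every finitely supported
function $g$ on $W=W(H)$,
\[
\sum_{u\in Y\cap W}g(u)^{2}\leq C\sum_{u,u'\in W,\ u\sim u'}
\bigl(g(u)-g(u')\bigr)^{2}.
\]
\end{enumerate}

The second construction finds large uniformly shuffled sets inside the
interchange process. There are constants $c_{1},c_{2}\in(0,1]$ and $C_{1}$ such
that the following holds for every integer $k\geq4/c_{2}$ and all $\beta$ large
enough in terms of $k$. Put $m=\lfloor c_{1}R^{d}/k\rfloor$. Along with
$\pi=\pi_{\beta}$ one can sample a partition $\cP$ of $V$ into finite
\emph{blocks}, a set of \emph{sound} cells, and for each sound cell $u$ a family
$\cM_{u}$ of $m$ blocks, such that:
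\begin{enumerate}
\item[(S1)] Given all of these, let $\sigma$ permute every block uniformly and
independently. Then $\pi\sigma$ has the same law as $\pi$.
\item[(S2)] The blocks of $\cM_{u}$ lie in $B(u,R/2)$ and have between $k$ and
$C_{1}k$ points. Let $u,u'$ be sound, and equal or adjacent. If
$\cS\subset\cM_{u}$ and $\cS'\subset\cM_{u'}$ have at least $m/10$ blocks each,
then $\pi$ maps at least $c_{2}km$ points of $\bigcup\cS$ into $\bigcup\cS'$.
\item[(S3)] Any $n$ cells at mutual distances greater than $C\beta$ are all
unsound with probability at most $e^{-c_{k}\beta n}$.
\end{enumerate}

\medskip\noindent\emph{Conclusion of the proof.}
Condition on everything except $\sigma$. Form a directed multigraph whose
vertices are the blocks and whose edges are the points $x\in V$. The edge $x$ goes
from the block of $x$ to the block of $\pi(x)$. A block $b$ has in-degree and
out-degree $|b|$, and $\sigma\pi$ is a uniform pairing. Fix a finite set $\Lambda$
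of blocks, merge all other blocks into a vertex $\dagger$, and discard the loops
at $\dagger$. We now delete the cycles of $\sigma\pi$ which stay in $\Lambda$, as
in Lemma \ref{lem:det}.

While deleting we keep, for each sound cell $u$, a \emph{core}
$\cC_{u}\subset\cM_{u}$ and a counter $N_{u}$. Initially $\cC_{u}=\cM_{u}$ and
$N_{u}=0$. Call $u$ \emph{broken} if $N_{u}\geq\frac12c_{2}km$. At any time $H$
is the set of cells which are unsound or broken, and $W=W(H)$. The rules are:
\begin{enumerate}
\item[(a)] When we delete an edge whose tail is in $\cC_{u}$ with $u\in W$, we
add $1$ to $N_{u}$. Then we update $H$ and $W$.
\item[(b)] At the start, and after each deletion and update, we prune the core of
every $u\in W$. As long as there is an $\cS\subset\cC_{u}$ with
$0<|\cS|\leq|\cC_{u}|/2$ from which fewer than $\frac12c_{2}k|\cS|$ undeleted
edges lead to $\cC_{u}\setminus\cS$, we remove the first such $\cS$ (in some fixed
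order) from $\cC_{u}$.
\end{enumerate}
These rules make sense for any sequence of deleted edges, and both $W$ and the
cores only shrink. In particular, if $u\in W$ now, then every deleted edge whose
tail is in the present core $\cC_{u}$ has been counted in $N_{u}$.

We claim that $|\cC_{u}|>0.9m$ as long as $u\in W$. If not, stop at the first
removal after which at least $m/10$ blocks are gone. At least $0.45m$ blocks
remain. By (S2), at least $c_{2}km$ edges of the original graph lead from removed
blocks to remaining ones. Fewer than $\frac12c_{2}km$ of them were undeleted when
their tail was pruned, by (b). The others were counted in $N_{u}$, so $u$ is
broken. This contradicts $u\in W$.

Consequently, by (S2), more than $\frac12c_{2}km$ undeleted edges lead from
$\cC_{u}$ to $\cC_{u'}$ whenever $u\sim u'$ are in $W$. Let $E'$ be the set of
undeleted edges, possibly with one edge removed. As $c_{2}k\geq4$, the set $E'$
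has at least $\frac14c_{2}km$ edges between two such cores. It also has at least
$\frac14c_{2}k|\cS|$ edges between $\cS$ and $\cC_{u}\setminus\cS$ whenever
$|\cS|\leq|\cC_{u}|/2$.

Let $f$ be a function on the blocks which vanishes outside $\Lambda$. For
$u\in W$ let $g(u)$ be its mean on $\cC_{u}$. The degrees in a core are at most
$2C_{1}k$. So Cheeger's inequality, applied in each core, gives
\begin{equation}\label{eq:cheeger}
k\sum_{u\in W}\sum_{b\in\cC_{u}}\bigl(f(b)-g(u)\bigr)^{2}\leq C\cE_{E'}(f).
\end{equation}
For an edge of $E'$ from $b\in\cC_{u}$ to $b'\in\cC_{u'}$ we have
\[
\tfrac13\bigl(g(u)-g(u')\bigr)^{2}\leq\bigl(g(u)-f(b)\bigr)^{2}
+\bigl(f(b)-f(b')\bigr)^{2}+\bigl(f(b')-g(u')\bigr)^{2}.
\]
Sum over these edges and over all adjacent $u,u'\in W$. With \eqref{eq:cheeger}
this gives
\begin{equation}\label{eq:coarse}
km\sum_{u,u'\in W,\ u\sim u'}\bigl(g(u)-g(u')\bigr)^{2}\leq C\cE_{E'}(f).
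\end{equation}

Fix a witness $Y$, and declare active the blocks of $\Lambda$ which lie in a core
$\cC_{u}$ with $u\in Y\cap W$. By \eqref{eq:cheeger}, \eqref{eq:coarse} and (H3),
\[
\sum_{b\text{ active}}|b|f(b)^{2}\leq2C_{1}k\sum_{u\in Y\cap W}
\Bigl(m\,g(u)^{2}+\sum_{b\in\cC_{u}}\bigl(f(b)-g(u)\bigr)^{2}\Bigr)
\leq\kappa\,\cE_{E'}(f).
\]
The point is that $\kappa$ does not depend on $k$, $\beta$, $Y$ or $\Lambda$. So
Lemma \ref{lem:det} applies, with $N$ the sum of the final values of $N_{u}$ over
the sound $u\in Y$, and with $|U_{0}|\leq m|Y|$. If at least half the cells of $Y$
end up broken then $N\geq\frac14c_{2}km|Y|$. This has probability at most
\[
\bigl(2\lambda^{-c_{2}k/4}\bigr)^{m|Y|}\leq e^{-m|Y|},
\]
once $k$ is fixed to be a large enough constant.

Now remove the conditioning. By (H2), every subset of $Y$ of size at least
$|Y|/2$ contains at least $c|Y|/R$ cells at mutual distances greater than
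$C\beta=CR^{2}$. By (S3), the probability that at least half the cells of $Y$ are
unsound is at most $2^{|Y|}e^{-c_{k}R|Y|}$. So at the end of the deletion
\[
\PP(Y\subset H)\leq e^{-m|Y|}+2^{|Y|}e^{-c_{k}R|Y|}.
\]
Both $m$ and $R$ tend to infinity with $\beta$. By (H1) there is a $\beta_{0}$
such that for $\beta\geq\beta_{0}$, any given cell $u$ is still in $W$ at the end
with probability at least $\frac12$.

On this event at least $0.9km$ edges have their tail in $\cC_{u}$, and fewer than
$\frac12km$ of them have been deleted. So the blocks of $\cM_{u}$ contain at least
$0.4km\geq cR^{d}$ points whose $\sigma\pi$-cycles leave $\Lambda$. Let $\Lambda$
consist of the blocks meeting $B(u,r)$, and let $r\to\infty$. With probability at
least $\frac12$, the blocks of $\cM_{u}$ contain at least $cR^{d}$ points on
infinite cycles of $\sigma\pi$. The same is true of
$\pi\sigma=\sigma^{-1}(\sigma\pi)\sigma$, because $\sigma$ preserves the blocks.
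By (S1), with probability at least $\frac12$ the ball $B(u,R)$ contains at least
$cR^{d}$ points on infinite cycles of $\pi_{\beta}$. Together with (V), this
gives the statement about transitive graphs.

Changing the clocks of finitely many edges changes $\pi_{\beta}$ at finitely many
points, and this does not affect the existence of an infinite cycle. Kolmogorov's
zero-one law completes the proof.
\end{proof}

\subsection*{Appendix: holes}

We remove holes scale by scale and follow a function through its medians. At each
scale a bounded number of holes is tolerated, since it does not affect the
isoperimetric inequality for large sets.

\begin{lem}
Assume \textup{(V)} and \textup{(I)} with $d>2$. For every $R\geq10$ there are a
decreasing map $H\mapsto W(H)\subset X\setminus H$ and a family of witnesses which
satisfy \textup{(H1)--(H3)}.
\end{lem}

\begin{proof}
We first transfer (I) to an $s$-net $X'$ with $s\geq10$. Let $\rho\geq1$,
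$I=X'\cap B(x,\rho s)$ and $S\subset X'$. Let $b$ be the number of adjacent pairs
in $X'\cap B(x,(2K+2)\rho s)$ with exactly one point in $S$. Then
\begin{equation}\label{eq:net}
\min(|I\cap S|,|I\setminus S|)\leq C\rho\,b.
\end{equation}
To see this, assume that the minimum $h$ is positive and put
$\phi(y)=\dist(y,S)-\dist(y,X'\setminus S)$. The balls $B(u,s/4)$, $u\in X'$, are
disjoint. On such a ball $\phi<-s/2$ if $u\in S$, and $\phi>s/2$ if $u\notin S$.
Apply (I) in $B(x,2\rho s)$ to the set $\{\phi\leq t\}$, where $|t|\leq s/2$. It
has at least $cs^{d}h/(\rho s)$ boundary edges in $B(x,2K\rho s)$. As $\phi$ is
$2$-Lipschitz, integration over $t$ shows that at least $cs^{d}h/\rho$ edges of
this ball have an end with $|\phi|\leq s$. Such an end is within distance $2s$ of
both $S$ and $X'\setminus S$. So there are at most $Cs^{d}b$ such edges, and
\eqref{eq:net} follows.

Let $\ell$ be a large constant, chosen below. Until it is chosen, $c$ and $C$ do
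not depend on it. Put $R_{j}=R\ell^{j}$ and $a=10K+2$. Let $X_{j}$ be an
$R_{j}$-net, with $X_{0}=X$. For $u\in X_{j+1}$ let
\[
J(u)\subset I(u)\subset O(u)
\]
be the sets of points of $X_{j}$ within distance $R_{j+1}$, $5R_{j+1}$ and
$aR_{j+1}$ of $u$. By (V), each has between $c\ell^{d}$ and $C\ell^{d}$ points.
By \eqref{eq:net}, for every $S\subset X_{j}$,
\begin{equation}\label{eq:IO}
\min(|I(u)\cap S|,|I(u)\setminus S|)\leq C\ell\cdot
\#\{\text{adjacent pairs in }O(u)\text{ split by }S\}.
\end{equation}

The only witness \emph{rooted} at $u\in X_{0}$ is $\{u\}$. A witness rooted at
$u\in X_{j+1}$ is the union of two witnesses, rooted at points of $O(u)$ whose
distance is greater than $4aR_{j}$. By induction, a witness rooted at $u\in X_{j}$
lies in $B(u,2aR_{j})$ and has exactly $2^{j}$ points, and there are at most
$(C\ell^{2d})^{2^{j}-1}$ of them. For $i\leq j$, such a witness is a disjoint
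union of witnesses rooted at distinct points of $X_{i}$. So for every $i\geq0$,
\begin{equation}\label{eq:frost}
\text{a ball of radius }3aR_{i}\text{ contains at most }C2^{i}
\text{ points of any witness.}
\end{equation}

Call $u\in X_{j}$ \emph{bad} if $H$ contains a witness rooted at $u$, and
\emph{good} otherwise. Let $u\in X_{j+1}$ be good. The bad points of $O(u)$ are
within distance $4aR_{j}$ of each other, so at most $C$ adjacent pairs in $O(u)$
involve a bad point. Consider the components of the good points of $O(u)$. By
\eqref{eq:IO}, any union of components either contains or misses at most $C\ell$
points of $I(u)$. For large $\ell$ we have $|I(u)|\gg\ell$. It follows that exactly
one component misses at most $C\ell$ points of $I(u)$: otherwise all components
would be small, and adding them one at a time would produce a union violating the
last sentence. Call this component $\Gamma(u)$. It can only shrink as $H$ grows.
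If $O(u)$ has no bad points then $\Gamma(u)\supset I(u)$, again by \eqref{eq:IO}.

Call $u_{j}\in X_{j}$ \emph{supported} if there are good points
$u_{j+1},u_{j+2},\dotsc$ with $u_{i}\in\Gamma(u_{i+1})$ for all $i\geq j$. If
$u\in X_{j+1}$ is supported, then so is every point of $\Gamma(u)$. Let $W(H)$ be
the set of supported points of $X_{0}$. It avoids $H$ and decreases with $H$.

Let $g$ be a finitely supported function on $W(H)$. Extend it to the supported
points of all levels, by letting $g(u)$ be a median value of $g$ on
$\Gamma(u)\cap J(u)$. (We regard the $X_{j}$ as disjoint.) Let $\cE_{j}$ be the
sum of $(g(v)-g(v'))^{2}$ over adjacent supported points of $X_{j}$. For supported
$u\in X_{j+1}$, let $\cE(u)$ be the part of this sum with $v,v'\in\Gamma(u)$. Then
$\sum_{u}\cE(u)\leq C\cE_{j}$.

Let $u\sim u'$ be supported points of $X_{j+1}$, and let $g(u')<t<g(u)$. Put
$S=\{v\in\Gamma(u):g(v)>t\}$. The set $S$ contains half of $\Gamma(u)\cap J(u)$
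and misses half of $\Gamma(u')\cap J(u')$, and both of these sets lie in $I(u)$.
By \eqref{eq:IO}, $S$ splits at least $c\ell^{d-1}$ adjacent pairs in $O(u)$. All
but $C$ of them lie in $\Gamma(u)$. Integrating over $t$ and using the
Cauchy--Schwarz inequality,
\[
c\ell^{d-1}\bigl(g(u)-g(u')\bigr)\leq
\sum_{v,v'\in\Gamma(u),\ v\sim v'}|g(v)-g(v')|
\leq\bigl(C\ell^{d}\,\cE(u)\bigr)^{1/2}.
\]
Hence $\cE_{j+1}\leq C\ell^{2-d}\cE_{j}$. If $g(u)\neq0$, then $g$ is nonzero on
half of $\Gamma(u)\cap J(u)$. So the size of the support of $g$ is multiplied by
at most $C\ell^{-d}$ from one level to the next. Since $d>2$, we can now fix
$\ell$ so large that $\cE_{j+1}\leq\cE_{j}/8$ and $g$ vanishes on all high levels.

Let $Y$ be a witness. For each $y\in Y\cap W(H)$ choose a chain
$y=y_{0},y_{1},\dotsc$ as in the definition of a supported point. Then
$g(y)=\sum_{j\geq0}(g(y_{j})-g(y_{j+1}))$. The set $\Gamma(y_{j+1})$ is connected,
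contains $y_{j}$, and contains a point where $g$ equals $g(y_{j+1})$. Therefore
$(g(y_{j})-g(y_{j+1}))^{2}\leq C\cE(y_{j+1})$. Since
$\dist(y,y_{j+1})\leq2aR_{j+1}$, by \eqref{eq:frost} at most $C2^{j}$ points $y$
share the same $y_{j+1}$. So
\[
\Bigl(\sum_{y\in Y\cap W(H)}g(y)^{2}\Bigr)^{1/2}
\leq\sum_{j\geq0}\bigl(C2^{j}8^{-j}\cE_{0}\bigr)^{1/2}\leq C\cE_{0}^{1/2}.
\]
This is (H3). Property (H2) follows from \eqref{eq:frost}, because
$2^{i}\leq\ell^{i}$.

For (H1), assign to $u\in X$ all witnesses rooted at points of
$X_{j}\cap B(u,2aR_{j+1})$, $j\geq0$. At most $C^{2^{j}}$ of them have size
$2^{j}$. Suppose that $H$ contains none of them, and let $u_{j}$ be a point of
$X_{j}$ nearest to $u$. Then $O(u_{j+1})$ has no bad points. So $u_{j+1}$ is good
and $u_{j}\in I(u_{j+1})\subset\Gamma(u_{j+1})$ for every $j$. Thus $u\in W(H)$.
\end{proof}

\subsection*{Appendix: shuffles}

We use two known results. Let $p_{t}(x,y)$ be the transition probability of a
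single particle. Condition (I) is the $L^{1}$ Poincar\'e inequality. Together with
(V) it implies the $L^{2}$ Poincar\'e inequality \cite{HK00}, and then Delmotte's
Gaussian lower bound \cite{D99} gives
\begin{equation}\label{eq:heat}
p_{t}(x,y)\geq ct^{-d/2}\qquad\text{if $t\geq C$ and }\dist(x,y)\leq10\sqrt{t}.
\end{equation}
The second result is Liggett's comparison of the exclusion process with
independent particles \cite[Chapter VIII, Proposition 1.7]{L85}. For a finite set
$A$ and a bounded function $\varphi\geq0$,
\begin{equation}\label{eq:liggett}
\EE\prod_{x\in A}\varphi(\pi_{t}(x))\leq\prod_{x\in A}\EE\varphi(\pi_{t}(x)).
\end{equation}

\begin{lem}
Assume \textup{(V)} and \textup{(I)}. For suitable $c_{1},c_{2},C_{1}$, every
$k\geq4/c_{2}$ and all large $\beta$, there are blocks and sound cells which
satisfy \textup{(S1)--(S3)}.
\end{lem}

\begin{proof}
Partition $V$ into connected \emph{tiles} with between $2k$ and $C_{1}k$ points.
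For instance, take the Voronoi cells of a net at scale $Ck^{1/d}$, breaking ties
by a fixed order of the net. Let $Q$ be a tile, $j\geq1$ an integer and $\xi$ a
permutation of $Q$. Consider the event that during $[j-1,j]$ no edge leaving $Q$
rings, and the rings inside $Q$ produce $\xi$. Its probability is at least
$\eta/|Q|!$ for some $\eta=\eta(k)>0$, and we may assume that $T=1/(4\eta)$ is an
integer. Using an independent uniform variable for each pair $(Q,j)$, select from
each of these events a sub-event of probability exactly $\eta/|Q|!$. For
$j\leq T$, call $(Q,j)$ a \emph{shuffle} if one of its sub-events occurs. This has
probability $\eta$.

Let $\mathcal{F}$ record which pairs are shuffles, and all rings except those
inside shuffles. Given $\mathcal{F}$, the permutations $\xi_{Q,j}$ performed by
the shuffles are independent and uniform. Put two vertices in the same block if
their particles have the same first shuffle. A vertex whose particle takes part in
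no shuffle is a block by itself. The partition $\cP$, and the trajectory of each
particle up to its first shuffle, are $\mathcal{F}$-measurable.

Let $b$ be the block of the shuffle $(Q,j)$, and let $\iota:b\to Q$ give the
positions of its particles at time $j-1$. Replace $\xi_{Q,j}$ by
$\xi_{Q,j}\circ\iota\sigma\iota^{-1}$, where $\iota\sigma\iota^{-1}$ is extended
by the identity on $Q\setminus\iota(b)$. Do this for all shuffles at once. The law
of the $\xi_{Q,j}$ given $\mathcal{F}$ does not change. After its first shuffle,
the particle $x$ now follows the old trajectory of $\sigma(x)$. Indeed, the
modifications at later shuffles move only those particles which have met no
shuffle before. So $\pi$ is replaced by $\pi\sigma$, which proves (S1).

Call a shuffle $(Q,j)$ \emph{useful} if its block has at least $|Q|/2$ points, and
every particle which is in $Q$ at time $j-1$ stays within distance $r$ of $Q$
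throughout $[0,T]$. Here $r=r(k)$ is a large constant. Follow backwards in time
the particle which is at a given point of $Q$ at time $j-1$. In each earlier unit
interval it takes part in a shuffle with probability $\eta$. So it has met an
earlier shuffle with probability at most $T\eta=\frac14$. By Markov's inequality,
with probability at least $\frac12$ at most half the particles in $Q$ have done
so. This event is independent of the interval $[j-1,j]$. For $r$ large the
condition on the trajectories fails with probability at most $\eta/4$. So $(Q,j)$
is a useful shuffle with probability at least $\eta/4$. This event depends only on
the clocks and auxiliary variables within distance $C_{k}$ of $Q$.

For a cell $u$ and large $\beta$, at least $cR^{d}/k$ tiles lie in $B(u,R/3)$. The
expected number of useful shuffles on these tiles is at least $cR^{d}/(16k)$. Take
$c_{1}$ small. Splitting the pairs $(Q,j)$ into $C_{k}$ classes of independent
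ones and using Hoeffding's inequality, we find that with probability at least
$1-e^{-c_{k}R^{d}}$ there are $m$ useful shuffles on these tiles. In that case let
$\cM_{u}$ consist of the blocks of the first $m$ of them, in some fixed order.
These blocks have between $k$ and $C_{1}k$ points. They lie in $B(u,R/2)$, and so
do their images under $\pi_{T}$.

Condition on the time interval $[0,T]$. Let $u,u'$ be equal or adjacent, with
$\cM_{u}$ and $\cM_{u'}$ both defined, and let $\cS,\cS'$ be as in (S2). Put
$A=\pi_{T}(\bigcup\cS)$ and $A'=\bigcup\cS'$. Both have at least $km/10$ points.
Let $N$ be the number of particles which are in $A$ at time $T$ and in $A'$ at
time $\beta$. By \eqref{eq:heat} at time $\beta-T\geq\beta/2$,
\[
\EE N\geq cR^{-d}(km/10)^{2}\geq4c_{2}km,
\]
with $c_{2}$ independent of $k$. By \eqref{eq:liggett} with
$\varphi=\exp(-\mathbf{1}_{A'})$, we have $\EE e^{-N}\leq e^{-\EE N/2}$. Hence
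\[
\PP(N<c_{2}km)\leq e^{-c_{2}km}\leq e^{-4m}.
\]
There are at most $4^{m}$ choices of $\cS$ and $\cS'$. So with probability at
least $1-e^{-m}$ we have $N\geq c_{2}km$ for all of them.

Call $u$ sound if
\begin{itemize}
\item $\cM_{u}$ is defined;
\item the last conclusion holds for $u'=u$, and for every $u'\sim u$ for which
$\cM_{u'}$ is defined; and
\item no particle starting in $B(u,R)$ jumps more than $C\beta$ times by time
$\beta$.
\end{itemize}
Then (S2) holds. A particle jumps at rate at most $K$, so the last condition fails
with probability at most $KR^{d}e^{-\beta}$. Since $R^{d}\geq\beta$, a cell is
unsound with probability at most $e^{-c_{k}\beta}$. Finally, the soundness of $u$
is determined by the clocks and auxiliary variables within distance $C\beta$ of
$u$. This gives (S3).
\end{proof}

\begin{thebibliography}{DGRSY20}
\bibitem[AB51]{AB51} Tatyana van Aardenne-Ehrenfest and Nicolaas G. de Bruijn,
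\emph{Circuits and trees in oriented linear graphs}, Simon Stevin \textbf{28}
(1951), 203--217.
\bibitem[AK13]{AK13} Gil Alon and Gady Kozma, \emph{The probability of long cycles
in interchange processes}, Duke Math. J. \textbf{162} (2013), 1567--1585.
\bibitem[A03]{A03} Omer Angel, \emph{Random infinite permutations and the cyclic
time random walk}, Discrete Math. Theor. Comput. Sci. Proc. \textbf{AC} (2003),
9--16.
\bibitem[BS96]{BS96} Itai Benjamini and Oded Schramm, \emph{Percolation beyond
$\Z^{d}$, many questions and a few answers}, Electron. Comm. Probab. \textbf{1}
(1996), 71--82.
\bibitem[CS95]{CS95} Thierry Coulhon and Laurent Saloff-Coste,
\emph{Vari\'et\'es riemanniennes isom\'etriques \`a l'infini}, Rev. Mat.
Iberoamericana \textbf{11} (1995), 687--726.
\bibitem[D99]{D99} Thierry Delmotte, \emph{Parabolic Harnack inequality and
estimates of Markov chains on graphs}, Rev. Mat. Iberoamericana \textbf{15}
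(1999), 181--232.
\bibitem[DSZ10]{DSZ10} Margherita Disertori, Thomas Spencer and Martin Zirnbauer,
\emph{Quasi-diffusion in a 3D supersymmetric hyperbolic sigma model}, Comm. Math.
Phys. \textbf{300} (2010), 435--486.
\bibitem[DGRSY20]{DGRSY20} Hugo Duminil-Copin, Subhajit Goswami, Aran Raoufi,
Franco Severo and Ariel Yadin, \emph{Existence of phase transition for percolation
using the Gaussian free field}, Duke Math. J. \textbf{169} (2020), 3539--3563.
\bibitem[EST25]{EST25} Philip Easo, Franco Severo and Vincent Tassion,
\emph{Counting minimal cutsets and $p_{c}<1$}, Forum Math. Pi (2025).
arXiv:2412.04539.
\bibitem[ES22]{ES22} Dor Elboim and Allan Sly, \emph{Infinite cycles in the
interchange process in five dimensions}, arXiv:2211.17023.
\bibitem[HK00]{HK00} Piotr Haj{\l}asz and Pekka Koskela, \emph{Sobolev met
Poincar\'e}, Mem. Amer. Math. Soc. \textbf{145} (2000), no. 688.
\bibitem[H13]{H13} Alan Hammond, \emph{Infinite cycles in the random stirring
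model on trees}, Bull. Inst. Math. Acad. Sin. (N.S.) \textbf{8} (2013), 85--104.
\bibitem[HST26]{HST26} Ivailo Hartarsky, Franco Severo and Augusto Teixeira,
\emph{Weighted isoperimetry implies percolation}, arXiv:2609.07768.
\bibitem[K07]{K07} Gady Kozma, \emph{Percolation, perimetry, planarity}, Rev. Mat.
Iberoamericana \textbf{23} (2007), 671--676.
\bibitem[L85]{L85} Thomas M. Liggett, \emph{Interacting particle systems},
Springer-Verlag, New York, 1985.
\bibitem[O26]{O26} OpenAI, \emph{Spontaneous magnetization in the quantum
Heisenberg ferromagnet}, preprint (2026), \texttt{github.com/openai/math}.
\bibitem[R15]{R15} Bal\'azs R\'ath, \emph{A short proof of the phase transition
for the vacant set of random interlacements}, Electron. Commun. Probab.
\textbf{20} (2015), no. 3.
\bibitem[S05]{S05} Oded Schramm, \emph{Compositions of random transpositions},
Israel J. Math. \textbf{147} (2005), 221--243.
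\bibitem[Te16]{Te16} Augusto Teixeira, \emph{Percolation and local isoperimetric
inequalities}, Probab. Theory Related Fields \textbf{165} (2016), 963--984.
\bibitem[T93]{T93} B\'alint T\'oth, \emph{Improved lower bound on the
thermodynamic pressure of the spin $1/2$ Heisenberg ferromagnet}, Lett. Math.
Phys. \textbf{28} (1993), 75--84.
\end{thebibliography}
\end{document}
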